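\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,url}

\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\ca}[1]{\mathcal{#1}}
\newcommand{\baire}{\ca{N}}
\newcommand{\bolds}{\boldsymbol{\Sigma}}
\newcommand{\boldp}{\boldsymbol{\Pi}}
\newcommand{\boldd}{\boldsymbol{\Delta}}
\newcommand{\dec}{\mathrm{dec}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\rt}{\langle\rangle}
\newcommand{\PP}{\mathbb{P}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{decconjecture}{The Decomposability Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Generic codes and decomposability]{Generic Borel codes and decomposability of Borel functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

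\begin{document}

\begin{abstract}
Gregoriades, Kihara and Ng proved a weak form of the Decomposability Conjecture for Borel functions by extending the Shore--Slaman Join Theorem to Polish spaces. We give a short proof of their theorem which uses no degree theory. Apart from one application of Louveau's separation theorem, which their proof also makes, it rests on Baire category and compactness. The argument yields pieces of the conjectured complexity, and so it proves the Decomposability Conjecture itself, at all finite levels and in ZFC.
\end{abstract}

\maketitle

\section{Introduction}

Luzin asked whether each Borel function is the union of countably many continuous ones. The answer is negative, and this leads to the problem of recognizing the decomposable functions by the way in which they pull back Borel sets.

Let $f:\ca{A}\to\ca{Y}$ be a function between separable metrizable spaces. We write $f^{-1}\bolds^0_m\subseteq\bolds^0_n$ if the preimage of every $\bolds^0_m$ subset of $\ca{Y}$ is $\bolds^0_n$ in $\ca{A}$. When $m=1$ one says that $f$ is \emph{$\bolds^0_n$-measurable}. We write $f\in\dec(\bolds^0_k,\boldd^0_n)$ if $\ca{A}$ can be partitioned into countably many $\boldd^0_n$ sets, on each of which $f$ is $\bolds^0_k$-measurable. For analytic $\ca{A}$, Jayne and Rogers \cite{JR} showed that $f^{-1}\bolds^0_2\subseteq\bolds^0_2$ is equivalent to $f\in\dec(\bolds^0_1,\boldd^0_2)$. The expected extension of their theorem is the following.

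\begin{decconjecture}[cf.~\cite{An,MR,PS}]
Let $1\leq m\leq n<\om$, and let $f$ map an analytic subset of a Polish space into a separable metrizable space. Then
\[
f^{-1}\bolds^0_m\subseteq\bolds^0_n\iff f\in\dec(\bolds^0_{n-m+1},\boldd^0_n).
\]
\end{decconjecture}

The implication from right to left is a routine computation. The other one was proved for $n=3$ by Semmes \cite{Se} on the Baire space, and by Ding, Kihara, Semmes and Zhao \cite{DKSZ} on all Polish spaces. For arbitrary $m$ and $n$ there is the following result.

\begin{theorem}[Gregoriades--Kihara--Ng {\cite[Theorem 1.1]{GKN}}]\label{thm:GKN}
Let $1\leq m\leq n$, let $\ca{X}$ and $\ca{Y}$ be Polish, let $\ca{A}\subseteq\ca{X}$ be analytic, and let $f:\ca{A}\to\ca{Y}$ satisfy $f^{-1}\bolds^0_m\subseteq\bolds^0_n$. Then $f\in\dec(\bolds^0_{n-m+1},\boldd^0_{n+1})$. If in addition $m\geq3$, and either $f$ is $\bolds^0_{n-1}$-measurable or its graph is $\bolds^0_m$, then $f\in\dec(\bolds^0_{n-m+1},\boldd^0_n)$.
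\end{theorem}

The purpose of this article is to give a simple proof of Theorem \ref{thm:GKN}. Our proof has no use for the additional hypotheses, so we obtain all three assertions at once, in a stronger form.

\begin{theorem}\label{thm:main}
Let $1\leq m\leq n<\om$, let $\ca{A}$ be an analytic subset of a Polish space $\ca{X}$, and let $\ca{Y}$ be separable metrizable. If $f:\ca{A}\to\ca{Y}$ satisfies $f^{-1}\bolds^0_m\subseteq\bolds^0_n$, then $f\in\dec(\bolds^0_{n-m+1},\boldd^0_n)$. Thus the Decomposability Conjecture is true.
\end{theorem}

Since $\boldd^0_n\subseteq\boldd^0_{n+1}$, this contains Theorem \ref{thm:GKN}.

Let us compare the available methods. Pawlikowski--Sabok \cite{PS} and Motto Ros \cite{MR} obtained the case $m=n$ of Theorem \ref{thm:GKN} from extensions of Solecki's dichotomy \cite{So}. Kihara \cite{Ki} brought the Shore--Slaman Join Theorem \cite{SS} to bear on the general case, under assumptions of uniformity and dimension. To remove these, the proof in \cite{GKN} develops a jump for the continuous degrees, proves cone avoidance and the Join Theorem for these degrees, and combines the transfinite Join Theorem with jump inversion. Later, Day and Marks \cite{DM} announced a characterization of the functions that are piecewise continuous on $\boldp^0_n$ sets, using a priority argument and assuming projective determinacy. Marks and Montalb\'an announced an extension of Solecki's dichotomy to all Borel levels, also based on a priority argument. Lutz \cite[Section 4]{Lu} states their result and derives a weak form of it from the Join Theorem.

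Our proof uses no degrees, dichotomy theorems, priority arguments or determinacy. From \cite{GKN} we keep only the first step, a short application of Louveau's separation theorem \cite{Lo}, which we repeat in Proposition \ref{prop:uniform}. The degree theory is replaced by three elementary lemmas, proved in full in Section \ref{sec:generic}.

The ideas behind these lemmas have the following sources. Our conditions are a variant of A.~W.~Miller's $\alpha$-forcing, and Lemma \ref{lem:rank} adapts his rank argument; see \cite{Mi79} and \cite[Section 7]{Mi95}. Computing the complexity of a forcing relation through the compactness of the side conditions is the central idea in the analysis of Kumabe--Slaman forcing \cite{SS}, and it is carried out for the Hilbert cube in \cite{GKN}. A related use of compactness occurs in \cite{Mi81}. What we add is the observation that this idea needs only an open compatibility relation. It therefore applies to $\alpha$-forcing, where one can read the value $f(x)$ directly from a condition.

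\subsection*{Notation}
The Baire space is $\baire=\om^\om$. For $P\subseteq X\times Z$ and $x\in X$ we put $P_x=\{z:(x,z)\in P\}$. The empty sequence is $\rt$, and $\sigma i$ is the finite sequence $\sigma$ followed by $i\in\om$. Borel classes in a subspace always refer to the relative topology. A set \emph{separates} $T$ from $T'$ if it contains $T$ and is disjoint from $T'$. Our general references are \cite{Ke,Mo}.

\subsection*{An outline of the proof}
We take a generic $\boldp^0_m$ set $E\subseteq\ca{Y}$, described by finite conditions which may mention points of $\ca{Y}$. By Louveau's theorem, the statement ``$f(x)\in E$'' has a $\boldp^0_n$ definition in $x$ which depends on the code of $E$ in a Borel way. This statement cannot be decided without mentioning $f(x)$. The Rank Lemma shows that the need to mention $f(x)$ already arises $m-1$ quantifiers further down, in a $\boldp^0_{n-m+1}$ part of the definition. The Compactness Lemma then recovers $f(x)$, in a $\bolds^0_{n-m+1}$-measurable way, from the conditions which force that part. Section \ref{sec:generic} contains the lemmas and Section \ref{sec:dec} the proof of Theorem \ref{thm:main}.

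\section{Generic Borel codes}\label{sec:generic}

In this section $m\geq2$ is fixed, $\ca{X}$ is a Polish space, $\ca{Y}$ is the Hilbert cube, and $\ca{U}$ is a countable base for $\ca{Y}$ with $\emptyset\in\ca{U}$.

\subsection{Codes and Conditions}
A \emph{node} is a sequence $\sigma\in\om^{\leq m}$, and its \emph{height} is $\hgt(\sigma)=m-|\sigma|$. The nodes of height $0$ are the \emph{leaves}. A \emph{code} is a function $c$ from the leaves to $\ca{U}$. With the product of the discrete topologies, the space $\ca{C}$ of codes is homeomorphic to $\baire$. The word ``Borel'' will refer to this topology. For $c\in\ca{C}$ put
\[
E^c_\sigma=c(\sigma)\ \text{ if $\sigma$ is a leaf},\qquad
E^c_\sigma=\ca{Y}\setminus\bigcup_{i\in\om}E^c_{\sigma i}\ \text{ otherwise}.
\]
Then $\{(c,y):y\in E^c_{\rt}\}$ is a $\boldp^0_m$ subset of $\ca{C}\times\ca{Y}$.

An \emph{atom} is a pair $(\sigma,U)$ with $\hgt(\sigma)=0$ and $U\in\ca{U}$, or a pair $(\sigma,y)$ with $\hgt(\sigma)\geq1$ and $y\in\ca{Y}$. Each atom determines a set of codes:
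\begin{align*}
[\sigma,U]&=\{c: c(\sigma)=U\} &&\text{if }\hgt(\sigma)=0,\\
[\sigma,y]&=\{c: y\notin\overline{c(\sigma i)}\text{ for all }i\} &&\text{if }\hgt(\sigma)=1,\\
[\sigma,y]&=\{c: y\in E^c_\sigma\} &&\text{if }\hgt(\sigma)\geq2.
\end{align*}
Note that $c\in[\sigma,y]$ always implies $y\in E^c_\sigma$. Two atoms \emph{clash} if they have one of the following forms:
\begin{enumerate}
\item[(C1)] $(\sigma,U)$ and $(\sigma,V)$, where $U\neq V$;
\item[(C2)] $(\sigma,y)$ and $(\sigma i,U)$, where $y\in\overline{U}$;
\item[(C3)] $(\sigma,y)$ and $(\sigma i,y)$.
\end{enumerate}
Clashing atoms determine disjoint sets. An atom whose node has height at least $2$ can clash only as in (C3).

A \emph{condition} is a finite set $p$ of atoms, no two of which clash. It \emph{mentions} $y$ if it contains an atom of the form $(\sigma,y)$. Two conditions are \emph{compatible} if their union is a condition. Let $[p]\subseteq\ca{C}$ be the intersection of the sets determined by the atoms of $p$. Then $[p]\cap[q]$ is $[p\cup q]$ if $p$ and $q$ are compatible, and is empty otherwise. So the sets $[p]$ form a base for a topology $\tau$ on $\ca{C}$, which refines the product topology. \emph{All notions of Baire category refer to $\tau$.}

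\begin{lemma}\label{lem:baire}
For every condition $p$, the set $[p]$ is nonmeager.
\end{lemma}

\begin{proof}
Consider a chain of conditions $p=p_0\subseteq p_1\subseteq\cdots$ whose union $H$ meets the following requirements.
\begin{enumerate}
\item[(a)] For each leaf $\sigma$, some atom $(\sigma,U)$ is in $H$.
\item[(b)] For each $(\sigma,y)\in H$ with $\hgt(\sigma)\geq2$ and each $i$, there is $j$ such that $H$ contains either $(\sigma ij,y)$ or an atom $(\sigma ij,U)$ with $y\in U$.
\end{enumerate}
The atoms in (a) define a code $c$. We check by induction on height that $c\in[\sigma,y]$ whenever $(\sigma,y)\in H$. At height $1$ this is the absence of clashes (C2). At greater heights, (b) and the induction hypothesis give for each $i$ some $j$ with $y\in E^c_{\sigma ij}$. So $y\notin E^c_{\sigma i}$ for each $i$, that is, $y\in E^c_\sigma$. Hence $c\in\bigcap_s[p_s]$.

Any one requirement can be met by adding at most one atom to the current condition $q$. For (a), add $(\sigma,\emptyset)$ if $\sigma$ has no value yet. For (b), suppose that $(\sigma,y)\in q$, so that $(\sigma i,y)\notin q$. Choose $j$ such that no node occurring in $q$ begins with $\sigma ij$. If $\sigma ij$ is not a leaf, add $(\sigma ij,y)$. If it is a leaf, add $(\sigma ij,U)$, where $y\in U$ and $\overline{U}$ omits the finitely many $z$ with $(\sigma i,z)\in q$. No clash arises.

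By bookkeeping we can therefore meet all requirements at the even steps, whatever extensions are made at the odd steps. In particular $[q]\neq\emptyset$ for every condition $q$. Now let $O_0,O_1,\dots$ be dense open sets. If $q$ is the current condition at the $s$-th odd step, then $[q]$ meets some $[r]\subseteq O_s$, and we extend $q$ to $q\cup r$. The resulting code lies in $[p]\cap\bigcap_sO_s$.
\end{proof}

We say that $p$ \emph{forces} $S\subseteq\ca{C}$, and write $p\Vdash S$, if $[p]\setminus S$ is meager. We need two facts about this relation.
\begin{enumerate}
\item[(F1)] Compatible conditions cannot force disjoint sets. In particular no condition forces $\emptyset$.
\item[(F2)] If $S_0,S_1,\dots$ are Borel, then $p\Vdash\ca{C}\setminus\bigcup_jS_j$ if and only if no condition compatible with $p$ forces any $S_j$.
\end{enumerate}
Lemma \ref{lem:baire} gives (F1), and hence the forward direction of (F2). If $p$ does not force $\ca{C}\setminus\bigcup_jS_j$, then some $[p]\cap S_j$ is nonmeager. This set has the Baire property, so it is comeager in some $[q]$. Then $q\Vdash S_j$, and $q$ is compatible with $p$ because $[q]$ meets $[p]$.

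\subsection{The Compactness Lemma}
We now topologize the conditions themselves. List the points mentioned by $p$, without repetition, as $y_1,\dots,y_l$, where $l\geq0$. Replacing each $y_i$ in $p$ by its index $i$ leaves a finite object $\pi$, the \emph{shape} of $p$. There are countably many shapes. Let $\PP$ be the set of all tuples $(\pi,y_1,\dots,y_l)$ obtained in this way. We treat these tuples as conditions; the order of the points has no bearing on compatibility or forcing.

Regard $\PP$ as a subspace of the disjoint sum of the compact spaces $\{\pi\}\times\ca{Y}^l$. Once the shapes are fixed, the absence of repetitions or clashes is either impossible or amounts to finitely many statements of the forms $y\neq z$ and $y\notin\overline{U}$. Therefore $\PP$ is open in this sum, and \emph{compatibility is an open subset of $\PP\times\PP$}.

A \emph{box} is a nonempty subset of $\PP$ of the form
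\[
L=\{\pi\}\times\overline{U_1}\times\dots\times\overline{U_l}\qquad(U_1,\dots,U_l\in\ca{U}).
\]
There are countably many boxes, and they are compact. The sets $\overline{U_i}$ are pairwise disjoint, since $L\subseteq\PP$. If $l\geq1$ we call $L$ \emph{proper}. In that case $V_L$ denotes the interior of $\overline{U_1}$, and $e(q)$ denotes the first point of $q\in L$. The following are immediate from the openness and the disjointness just noted.
\begin{enumerate}
\item[(B1)] If $q\in\PP$ is compatible with $p$, then $q$ lies in a box $L$ all of whose members are compatible with $p$. If $q$ has a first point $y$, we can arrange that $y\in V_L$.
\item[(B2)] If $L$ is a proper box and $q\in L$ mentions a point $y\in V_L$, then $e(q)=y$.
\end{enumerate}

\begin{definition}
A subset of $\ca{X}\times\ca{C}$ has \emph{level} $0$ if it is $V\times D$ with $V$ open and $D$ Borel. It has \emph{level} $k+1$ if its complement is a countable union of sets of level $k$. For $P\subseteq\ca{X}\times\ca{C}$ and $L\subseteq\PP$ we put
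\[
P^L=\{x\in\ca{X}:(\exists p\in L)\ p\Vdash P_x\}.
\]
\end{definition}

\begin{lemma}[The Compactness Lemma]\label{lem:compact}
Let $P$ have level $k$ and let $L\subseteq\PP$ be compact. Then $P^L$ is open if $k=0$, and is $\boldp^0_k$ if $k\geq1$.
\end{lemma}

\begin{proof}
If $P=V\times D$, then $P^L$ is $V$ or $\emptyset$. Suppose now that $P$ is the complement of $\bigcup_jQ_j$, where each $Q_j$ has level $k$. For a box $M$, let $O_M$ be the set of those $p\in\PP$ which are compatible with every member of $M$. It is open, because $M$ is compact and compatibility is open. By (F2) and (B1),
\[
p\nVdash P_x\iff\text{there are $j$ and a box $M$ with $x\in Q_j^M$ and $p\in O_M$}.
\]
Since $L$ is compact, $x\notin P^L$ holds exactly when there are finitely many pairs $(j_1,M_1),\dots,(j_s,M_s)$ such that
\[
L\subseteq O_{M_1}\cup\dots\cup O_{M_s}\quad\text{and}\quad x\in Q_{j_1}^{M_1}\cap\dots\cap Q_{j_s}^{M_s}.
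\]
The first clause does not involve $x$. So $\ca{X}\setminus P^L$ is a countable union of finite intersections of sets $Q_j^M$, and by the induction hypothesis it is $\bolds^0_{k+1}$.
\end{proof}

\subsection{The Rank Lemma}
A set $S\subseteq\ca{C}$ \emph{needs} the point $y\in\ca{Y}$ if there is a condition $p$ with two properties: some condition compatible with $p$ forces $S$, and every condition compatible with $p$ which forces $S$ mentions $y$.

\begin{lemma}[The Rank Lemma]\label{lem:rank}
Let $\ca{S}_0$ be a family of Borel subsets of $\ca{C}$, and let $\ca{S}_{r+1}$ consist of the complements of countable unions of members of $\ca{S}_r$. If $[\rt,y]\in\ca{S}_{m-1}$, then some member of $\ca{S}_0$ needs $y$.
\end{lemma}

\begin{proof}
Suppose not. The \emph{rank} of a condition $q$ is the largest $\hgt(\sigma)$ with $(\sigma,y)\in q$, or $0$ if $q$ does not mention $y$. We prove the following by induction on $r$.
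\begin{enumerate}
\item[$(*)_r$] If $S\in\ca{S}_r$ and $p$ is compatible with a condition forcing $S$, then $p$ is compatible with a condition of rank at most $r$ forcing $S$.
\end{enumerate}
Our supposition is $(*)_0$. Assume $(*)_r$, let $S=\ca{C}\setminus\bigcup_jS_j$ with $S_j\in\ca{S}_r$, and let $q\Vdash S$ be compatible with $p$. Delete from $q$ the atoms $(\sigma,y)$ with $\hgt(\sigma)\geq r+2$. The resulting condition $q'$ has rank at most $r+1$ and is compatible with $p$, so it is enough to show that $q'\Vdash S$. Otherwise, by (F2) and $(*)_r$, $q'$ is compatible with a condition $t$ of rank at most $r$ which forces some $S_j$. A deleted atom can clash only with an atom $(\sigma',y)$ such that $\hgt(\sigma')\geq r+1$, and $t$ has no such atom. So $t$ is compatible with $q$, contrary to (F1). This proves $(*)_{r+1}$.

The condition $\{(\rt,y)\}$ forces $[\rt,y]$. By $(*)_{m-1}$ with $p=\emptyset$, so does a condition $q$ of rank at most $m-1$. Then $(\rt,y)\notin q$. Choose $i$ such that no node occurring in $q$ begins with $i$. Then $q$ is compatible with $\{(\langle i\rangle,y)\}$, which forces the complement of $[\rt,y]$. This contradicts (F1).
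\end{proof}

\section{Uniformity in the codes and decomposability}\label{sec:dec}

We quote two classical results of effective descriptive set theory, in relativized form. They are used only in Proposition \ref{prop:uniform}.

\begin{lemma}[Louveau separation \cite{Lo}]\label{lem:louveau}
Let $\ep\in\baire$, let $\ca{X}$ be a Polish space with an $\ep$-recursive presentation, and let $1\leq n<\om$. If $T,T'\subseteq\ca{X}$ are $\Sigma^1_1(\ep)$ and some $\boldp^0_n$ set separates $T$ from $T'$, then so does a $\Pi^0_n(\ep,\gamma)$ set for some $\gamma\in\Delta^1_1(\ep)$.
\end{lemma}

\begin{lemma}[$\Delta^1_1$-selection {\cite[4D.6]{Mo}}]\label{lem:selection}
Let $W\subseteq\baire\times\baire$ be $\Pi^1_1(\ep)$. If each section $W_\alpha$ has a member in $\Delta^1_1(\ep,\alpha)$, then there is a Borel function $u:\baire\to\baire$ with $u(\alpha)\in W_\alpha$ for all $\alpha$.
\end{lemma}

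The next proposition and its proof are those of \cite[Theorem 1.5]{GKN}, adapted to our codes.

\begin{proposition}\label{prop:uniform}
In the setting of Section \ref{sec:generic}, let $\ca{A}\subseteq\ca{X}$ be analytic and let $f:\ca{A}\to\ca{Y}$ satisfy $f^{-1}\bolds^0_m\subseteq\bolds^0_n$. Then there is a set $R\subseteq\ca{X}\times\ca{C}$ of level $n$ such that $R_x=[\rt,f(x)]$ for all $x\in\ca{A}$.
\end{proposition}

\begin{proof}
Identify $\ca{C}$ with $\baire$. Since $f$ is Borel measurable, the sets
\[
T=\{(c,x)\in\ca{C}\times\ca{A}:f(x)\in E^c_{\rt}\}\quad\text{and}\quad T'=(\ca{C}\times\ca{A})\setminus T
\]
are Borel in $\ca{C}\times\ca{A}$, and hence analytic. Choose $\ep$ such that both are $\Sigma^1_1(\ep)$ and $\ca{X}$ has an $\ep$-recursive presentation. Let $G\subseteq\baire\times\ca{X}$ be the standard universal $\Pi^0_n(\ep)$ set, so that every $\Pi^0_n(\ep,\gamma)$ subset of $\ca{X}$ is $G_\beta$ for some $\beta$ recursive in $(\ep,\gamma)$. The set
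\[
W=\{(c,\beta):G_\beta\text{ separates $T_c$ from $T'_c$}\}
\]
is $\Pi^1_1(\ep)$. By the hypothesis on $f$, each $T_c=f^{-1}[E^c_{\rt}]$ is $\boldp^0_n$ in $\ca{A}$, so a $\boldp^0_n$ subset of $\ca{X}$ separates it from $T'_c$. Lemma \ref{lem:louveau}, with parameter $(\ep,c)$, shows that $W_c$ has a member in $\Delta^1_1(\ep,c)$.

Take $u$ from Lemma \ref{lem:selection}, and let $R$ be the preimage of $G$ under the map $(x,c)\mapsto(u(c),x)$. Then $R_x=[\rt,f(x)]$ for $x\in\ca{A}$. Preimages of open rectangles under this map have level $0$, so by induction preimages of $\boldp^0_k$ sets have level $k$. Thus $R$ has level $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $m=1$ there is nothing to prove. Let $m\geq2$ and put $k=n-m+1$. We may assume that $\ca{Y}$ is the Hilbert cube, since embedding $\ca{Y}$ into it affects neither the hypothesis nor the conclusion. It suffices to cover $\ca{A}$ by countably many $\bolds^0_n$ sets on which $f$ is $\bolds^0_k$-measurable. Indeed, such a cover refines to a countable $\boldp^0_{n-1}$ cover, and taking differences gives a $\boldd^0_n$ partition. Fix $R$ as in Proposition \ref{prop:uniform}.

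For a set $P$ of level $h\geq1$ and a proper box $L$, define
\[
\ca{A}(P,L)=\{x\in\ca{A}\cap P^L: e(q)=f(x)\text{ for every $q\in L$ with }q\Vdash P_x\}.
\]
For open $U\subseteq\ca{Y}$ the set $L_U=\{q\in L:e(q)\notin U\}$ is compact, and for $x\in\ca{A}(P,L)$ we have $f(x)\in U$ if and only if $x\notin P^{L_U}$. So by the Compactness Lemma,
\begin{equation}\label{eq:meas}
f\text{ is $\bolds^0_h$-measurable on }\ca{A}(P,L).
\end{equation}

\smallskip\noindent
\emph{Step 1. Countably many $\bolds^0_n$ sets, on each of which $f$ is $\bolds^0_{n-1}$-measurable, cover $\ca{A}$.}
Write the complement of $R$ as $\bigcup_jP_j$, where each $P_j$ has level $n-1$. For $j\in\om$ and a proper box $L$ put
\[
\ca{B}_{j,L}=f^{-1}[V_L]\cap P_j^L.
\]
This set is $\bolds^0_n$ in $\ca{A}$, because $f$ is $\bolds^0_n$-measurable and $P_j^L$ is $\boldp^0_{n-1}$.

Let $x\in\ca{A}$. By (F1), a condition which forces $(P_j)_x$ is incompatible with $\{(\rt,f(x))\}$. The clash must be of type (C3), so the condition mentions $f(x)$. It follows from (B2) that $\ca{B}_{j,L}\subseteq\ca{A}(P_j,L)$, and so $f$ is $\bolds^0_{n-1}$-measurable on $\ca{B}_{j,L}$ by \eqref{eq:meas}. Moreover $\{(\langle0\rangle,f(x))\}$ does not force $R_x$, so by (F2) some condition $q$ forces some $(P_j)_x$. List $f(x)$ first among the points of $q$, and take a box $L\ni q$ with $f(x)\in V_L$. Then $x\in\ca{B}_{j,L}$.

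If $m=2$ then $k=n-1$ and we are done. Assume from now on that $m\geq3$, so that $k\leq n-2$.

\smallskip\noindent
\emph{Step 2. Countably many sets $\ca{A}(Q,L)$, with $Q$ of level $k$, cover $\ca{A}$.}
Since $R$ has level $k+(m-1)$, it is obtained from a countable family $\ca{Q}$ of sets of level $k$ by $m-1$ rounds of taking complements of countable unions. Let $x\in\ca{A}$. As $R_x=[\rt,f(x)]$, the Rank Lemma gives $Q\in\ca{Q}$ such that $Q_x$ needs $f(x)$. Let $p$ witness this, and let $q\Vdash Q_x$ be compatible with $p$. List $f(x)$ first among the points of $q$. By (B1) there is a box $L\ni q$ with $f(x)\in V_L$, all of whose members are compatible with $p$. Every $q'\in L$ which forces $Q_x$ then mentions $f(x)$, and so $e(q')=f(x)$ by (B2). Hence $x\in\ca{A}(Q,L)$.

\smallskip\noindent
\emph{Step 3. Intersecting the two covers} (cf.~\cite[Corollary 1.2]{GKN}).
Let $\ca{B}$ be a set from Step 1 and $\ca{A}(Q,L)$ a set from Step 2. For $x\in\ca{B}$ we have
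\[
x\notin\ca{A}(Q,L)\iff x\notin Q^L\ \text{ or }\ (\exists U\in\ca{U})\,[f(x)\in U\ \&\ x\in Q^{L_U}].
\]
The sets $Q^L$ and $Q^{L_U}$ are $\boldp^0_{n-2}$, and $f$ is $\bolds^0_{n-1}$-measurable on $\ca{B}$. So the right side defines a $\bolds^0_{n-1}$ subset of $\ca{B}$. Thus $\ca{B}\cap\ca{A}(Q,L)$ is $\boldp^0_{n-1}$ in $\ca{B}$, and hence $\bolds^0_n$ in $\ca{A}$. These countably many intersections cover $\ca{A}$, and by \eqref{eq:meas} $f$ is $\bolds^0_k$-measurable on each of them.
\end{proof}

\section{The transfinite case}

We have treated only finite $m$ and $n$, as in Theorem \ref{thm:GKN}. Section 4 of \cite{GKN} contains a separate theorem for transfinite levels, which we have not reproved, and a corresponding Full Decomposability Conjecture. Miller's forcing and its rank analysis are available for countable ordinals, which suggests the following.

\begin{question}
Does the argument above, with $\om^{\leq m}$ replaced by a well-founded tree of infinite rank, prove the Full Decomposability Conjecture?
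\end{question}

\end{document}
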